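# Stability manifolds of quivers and graded hereditary algebras are Euclidean spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Broomhead, Pauksztello and Ploog proved that the stability manifold of a derived-discrete algebra of finite global dimension is contractible. Their categories are perfect derived categories of certain graded quivers of type $\widetilde A$. We determine the stability manifold of the perfect derived category of every finite graded quiver up to diffeomorphism. It is a Euclidean space if all oriented cycles have positive degree, and it is empty otherwise. In particular, $\operatorname{Stab}(D^b(kQ))$ is contractible for every finite acyclic quiver $Q$, tame or wild. The same holds for all finite-dimensional hereditary algebras and all quiver algebras with radical square zero.

## 1. Introduction

Let $k$ be a field. We write $\operatorname{Stab}(\mathcal D)$ for the whole space of locally finite stability conditions [Br] on a triangulated category $\mathcal D$.

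### Previous results

Broomhead, Pauksztello and Ploog [BPP, Theorems 7.1 and 8.10], using work of Qiu and Woolf [QW], proved that $\operatorname{Stab}(D^b(\Lambda))$ is contractible when $\Lambda$ is derived-discrete of finite global dimension. Pauksztello–Saorín–Zvonareva [PSZ] and Adachi–Mizuno–Yang [AMY] extended this to silting-discrete algebras.

Silting-discreteness is a strong finiteness condition. A connected acyclic graded quiver satisfies it only in type ADE, or in type $\widetilde A$ with unequal clockwise and anticlockwise degrees [F].

For non-Dynkin acyclic quivers, contractibility was known for the Kronecker quiver [Ok], the generalised Kronecker quivers [DK2], and type $\widetilde A$ [DK1, HKK, QZ]. For an arbitrary acyclic quiver, the best result I know is the theorem of Otani and Wu [OW] that the stability manifold is *connected*.

Contractibility fails for general triangulated categories. There are non-contractible components [CHQY], and there are disconnected stability manifolds even in the presence of a full exceptional collection (see [OY], which builds on work of Nordskova).

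### New results

We regard a $\mathbb Z$-graded algebra $R$ as a dg algebra with zero differential, graded cohomologically. Its perfect derived category is $\operatorname{per}R$.

**Theorem A.** *Let $Q$ be a finite quiver with $n\ge1$ vertices whose arrows have arbitrary integer degrees. Loops and oriented cycles are allowed. If every oriented cycle has positive degree, in particular if $Q$ is acyclic, then $\operatorname{Stab}(\operatorname{per}kQ)$ is diffeomorphic to $\mathbb R^{2n}$. Otherwise it is empty.*

The first assertion is a case of the following theorem. A graded algebra is *graded hereditary* if graded submodules of graded projective right modules are projective.

**Theorem B.** *Let $R\neq0$ be a graded hereditary $k$-algebra with $\dim R^d<\infty$ for all $d$ and $R^d=0$ for $d\ll0$. Then $K_0(\operatorname{per}R)$ is free of finite rank $n$, and:*

1. *For every $\sigma\in\operatorname{Stab}(\operatorname{per}R)$, the object $R$ has exactly $n$ stable factors up to shift and isomorphism. Their classes form a basis of $K_0(\operatorname{per}R)$.*
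2. *Every locally finite stability condition on $\operatorname{per}R$ has the support property.*
3. *$\operatorname{Stab}(\operatorname{per}R)$ is diffeomorphic to $\mathbb R^{2n}$. In particular, it is contractible.*

**Corollary C.** *Let $\Lambda$ be a finite-dimensional algebra with $n$ simple modules. Then $\operatorname{Stab}(D^b(\operatorname{mod}\Lambda))$ is diffeomorphic to $\mathbb R^{2n}$ if $\Lambda$ is derived equivalent to one of the following:*

- *(a) a hereditary algebra, for example the path algebra of any acyclic quiver;*
- *(b) $k\Delta/J^2$, where $\Delta$ is any finite quiver and $J$ is the arrow ideal;*
- *(c) a derived-discrete algebra of finite global dimension, with $k$ algebraically closed.*

Part (c) recovers the contractibility theorem of [BPP]. Part (a) includes types $\widetilde D$ and $\widetilde E$ and all wild quivers. Part (b) includes wild algebras of infinite global dimension. The results thus go well outside the silting-discrete class, although they are not claimed to cover every silting-discrete algebra.

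One cannot replace "diffeomorphic to $\mathbb R^{2n}$" by "biholomorphic to $\mathbb C^n$". For a wild Kronecker quiver, the stability manifold is the product of $\mathbb C$ with a half-plane [DK2].

### Method

We stratify the stability manifold by the stable factors of the projective modules. The masses and phases of these factors are local coordinates. An explicit support estimate shows that suitable paths in these coordinates cannot escape from the manifold. The stratum where all indecomposable projectives are stable is an open cell. Every other stratum carries a flow which pushes it into strata with fewer stable factors.

The use of a flow governed by the Harder–Narasimhan filtration of a test object is in the spirit of Bayer–Bridgeland [BB]. In type $A$, the strata were suggested by shortest-path trees on the flat surfaces of [HKK]. The relation between t-structures on hereditary categories and chains of subcategories or localisations, which underlies Lemma 3.1, appears in [SvR, AH].

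## 2. Preliminaries

### 2.1. Conventions and quoted results

We write $\mathcal X*\mathcal Y$ for the objects $M$ in triangles $X\to M\to Y\to X[1]$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. We say that $M$ has a *filtration with factors* $X_1,\dots,X_r$ if $M\in X_1*\dots*X_r$. Consecutive factors can be interchanged if the connecting map $X_{i+1}\to X_i[1]$ is zero, and deleted if it is invertible. We write $\langle\mathcal S\rangle$ for the extension closure of $\mathcal S$, and $\operatorname{tri}\mathcal S$ for the triangulated subcategory it generates.

For $\sigma=(Z,\mathcal P)$ we use the notation $\phi$, $\phi^\pm$, $m$ of [Br] for phase, extreme Harder–Narasimhan (HN) phases, and mass. The HN truncations are $\tau_{>t}$, $\tau_{\le t}$, and so on. Each $\mathcal P(\phi)$ is abelian of finite length, and its simple objects are the stable ones. The space $\operatorname{Stab}(\mathcal D)$ is metrisable, and $\phi^\pm(X)$ is continuous in $\sigma$, uniformly in $X$.

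An *ordered filtration* of $X\ne0$ is a filtration with stable factors of non-increasing phase. It refines the HN filtration by Jordan–Hölder filtrations. Its multiset of factors, the *stable factors* of $X$, is therefore well defined. Let $\ell_\sigma(X)$ be their number. The first factor has a nonzero map to $X$, and $X$ has a nonzero map to the last factor.

We use three published results.

**(U)** [Br, Lemmas 6.1 and 6.4]. If two stability conditions $(Z,\mathcal P)$ and $(Z,\mathcal P')$ satisfy $\mathcal P(\phi)\subset\mathcal P'([\phi-\epsilon,\phi+\epsilon])$ for some $\epsilon<1$ and all $\phi$, they are equal.

**(D)** [Br, Theorem 1.2], [Ba, Theorem 1.2]. Let $K_0(\mathcal D)$ be free of finite rank, with a Euclidean norm. Suppose $\sigma$ has the *support property*: $\|X\|\le C|Z(X)|$ for all semistable $X$. Then the map $\operatorname{Stab}(\mathcal D)\to\operatorname{Hom}(K_0(\mathcal D),\mathbb C)$ is a local homeomorphism at $\sigma$. It has a continuous section through $\sigma$ over the open ball of radius $1/C$ about $Z$. (For the last statement, apply [Ba] to the form $C^2|Z(v)|^2-\|v\|^2$, which is negative definite on the kernel of every charge in that ball.)

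**(BS)** (Brown–Stallings; [Mi, Lemma 3]). If every compact subset of a paracompact smooth manifold lies in an open subset diffeomorphic to $\mathbb R^d$, then the manifold is diffeomorphic to $\mathbb R^d$.

Call a set $\mathcal S$ of objects *simple-minded* if each $\operatorname{End}(S)$ is a division ring, $\operatorname{Hom}(S,S')=0$ for $S\ne S'$, and $\operatorname{Hom}(S,S'[d])=0$ for all $S,S'\in\mathcal S$ and $d<0$. The next lemma is standard; compare [KoY].

**Lemma 2.1.** *If $\mathcal S$ is simple-minded, then $\langle\mathcal S\rangle$ is the heart of a bounded t-structure on $\operatorname{tri}\mathcal S$. It has finite length and its simple objects are the members of $\mathcal S$.*

*Proof.* Every object of $\operatorname{tri}\mathcal S$ has a filtration by shifts of members of $\mathcal S$. For consecutive factors $S[d],S'[d']$ with $d<d'$, the connecting map is zero or invertible. By interchanging and deleting factors we make the shifts non-increasing. Hence $\langle\mathcal S\rangle$ is a heart by [Br, Lemma 3.2].

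A nonzero subobject of $S\in\mathcal S$ contains some $S'\in\mathcal S$, and the inclusion $S'\to S$ is invertible. So $S$ is simple, and the remaining claims follow. ∎

### 2.2. Graded modules

Until the end of §5, $R$ is as in Theorem B, $\mathcal D=\operatorname{per}R$, and $\operatorname{Stab}=\operatorname{Stab}(\mathcal D)$.

Let $\mathcal H$ be the category of finitely presented graded right $R$-modules, with grading shift $N(1)^d=N^{d+1}$. "Module" and "projective" always refer to $\mathcal H$. This category is Hom-finite and is closed under kernels, cokernels and extensions of graded modules. Every module has a projective resolution
$$0\to P^1\to P^0\to N\to0. \tag{1}$$
Put $\mathcal T=D^b(\mathcal H)=K^b(\operatorname{proj}\mathcal H)$. It is Krull–Schmidt, and each object is a finite direct sum of shifts of modules.

Let $\mathcal I$ be the set of isomorphism classes of indecomposable projectives. It is a basis of $K_0(\mathcal T)$. A nonzero map between members of $\mathcal I$ is injective, because its image is projective. So their endomorphism rings are division algebras, and the relation $\operatorname{Hom}(P,P')\neq0$ is a partial order on $\mathcal I$. In particular, distinct members of $\mathcal I$ have no common nonzero quotient, since that would give nonzero maps in both directions.

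The shift $(1)$ acts freely on $\mathcal I$ with finitely many orbits. Let $P_1,\dots,P_n$ be the representatives whose lowest nonzero degree is $0$, numbered compatibly with the partial order. Then
$$\operatorname{Hom}(P_i,P_j(d))=0\quad\text{if } d<0,\text{ or if } d=0\text{ and } i>j. \tag{2}$$

Let $\Omega$ be the set of functions $w:\mathcal I\to\mathbb R$ such that $w(P(1))=w(P)+1$ and
$$w(P)<w(P')\quad\text{whenever } P\ne P'\text{ and }\operatorname{Hom}(P,P')\ne0.$$
In the coordinates $w(P_i)$, it is defined by finitely many strict affine inequalities, since for each pair $(i,j)$ only the least relevant $d$ matters. By (2) it contains the point $w(P_i)=i/n$. So $\Omega$ is a nonempty open convex subset of $\mathbb R^n$.

Taking total complexes gives an exact functor $\pi:\mathcal T\to\mathcal D$ with $\pi F\cong\pi$, where $F=(1)[-1]$. Splitting the Hom complex of two total complexes by internal degree gives
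$$\operatorname{Hom}_{\mathcal D}(\pi X,\pi Y)=\bigoplus_{p\in\mathbb Z}\operatorname{Hom}_{\mathcal T}(X,F^pY), \tag{3}$$
compatibly with composition; compare [KaY, Theorem 1.3].

The functor $\pi$ is essentially surjective. Indeed, for $Y\in\mathcal D$ the cohomology $N=H^*Y$ lies in $\mathcal H$. In (1), the map $P^0\to N$ lifts to a map $P^0\to Y$ in $\mathcal D$ which vanishes on $P^1$. The induced map $\pi N\to Y$ is a quasi-isomorphism.

**Lemma 2.2.** *We have $K_0(\mathcal D)\cong\mathbb Z^n$ and $\operatorname{Stab}\neq\emptyset$.*

*Proof.* Let $K_i\subset P_i$ be the sum of the images of all maps $P_j\to P_i$ with $j<i$, and put $M_i=P_i/K_i$. The module $K_i$ is a projective quotient of a finite sum of such $P_j$, so it is itself such a sum. By induction the $\pi M_i$ generate $\mathcal D$ as a triangulated category.

By (2) and the definition of $K_j$, we have $\operatorname{Hom}(P_l,M_j(d))=0$ if $d<0$, or if $d=0$ and $l\ne j$. Also $\operatorname{End}(M_j)=\operatorname{End}(P_j)$. By (3),
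$$\operatorname{Hom}_{\mathcal D}(\pi M_i,\pi M_j[d])=\operatorname{Hom}(M_i,M_j(d))\oplus\operatorname{Ext}^1(M_i,M_j(d-1)).$$
Computing with the resolution $K_i\to P_i$ shows that the $\pi M_i$ are simple-minded. By Lemma 2.1 they are the simples of a finite length heart, so they form a basis of $K_0(\mathcal D)$. Sending each of them to $\sqrt{-1}$ defines a locally finite stability condition. ∎

**Lemma 2.3.** *Let $(Z,\mathcal P)\in\operatorname{Stab}$. Then $(Z\circ\pi,\pi^{-1}\mathcal P)$ is a stability condition on $\mathcal T$ whose slices have finite length. An object $E$ is stable if and only if $\pi E$ is stable.*

*Proof.* Fix $t$ and put $\mathcal X=\pi^{-1}\mathcal P(>t)$. By (3) and essential surjectivity, $\mathcal X^\perp=\pi^{-1}\mathcal P(\le t)$.

For $X\in\mathcal T$, write the truncation map $\tau_{>t}\pi X\to\pi X$ as $u:\pi A\to\pi X$. It has finitely many nonzero components $u_p:F^pA\to X$. If $f:Y\to X$ has source in $\mathcal X$, then $\pi f=ug$ for some $g$. Comparing components gives $f=\sum u_pg_p$ with $g_p:Y\to F^pA$. So the nonzero $u_p$ together form a right $\mathcal X$-approximation of $X$.

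In a Krull–Schmidt triangulated category $\mathcal T$, a subcategory $\mathcal X$ closed under extensions and summands and admitting right approximations satisfies $\mathcal T=\mathcal X*\mathcal X^\perp$ [IY, Proposition 2.3]. Thus truncation triangles lift to $\mathcal T$, and so do HN filtrations. The other axioms follow from (3).

On each slice, $\pi$ is exact and kills no nonzero object. Hence the slices have finite length, and $E$ is stable if $\pi E$ is. Conversely, let $E$ be stable and let $\pi A\subset\pi E$ be a stable subobject of the same phase. Some component $F^pA\to E$ is a nonzero map between stable objects of the same phase, hence invertible. So $\pi E\cong\pi A$ is stable. ∎

**From now on, objects, slices and HN filtrations are taken in $\mathcal T$**, while $\sigma$ still ranges over $\operatorname{Stab}(\mathcal D)$. Note that $\phi(E(1))=\phi(E)+1$. Every stable object is indecomposable, hence a shift of a module.

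## 3. The stable factors of the projectives

Fix $\sigma\in\operatorname{Stab}$. Let $\mathcal E=\mathcal E(\sigma)$ be the set of isomorphism classes of stable factors of projectives. The shift $(1)$ acts freely on $\mathcal E$ with finitely many orbits. So the set $\Phi$ of phases of members of $\mathcal E$ is a finite union of cosets of $\mathbb Z$. A *gap* is a component $(a,b)$ of $\mathbb R\setminus\Phi$. Its length is at most $1$.

For $t\notin\Phi$ put
$$\mathcal U_t=\operatorname{tri}\{\tau_{>t}P: P\in\mathcal I\},\qquad \mathcal V_t=\operatorname{tri}\{\tau_{\le t}P:P\in\mathcal I\}.$$

**Lemma 3.1.** *We have $\operatorname{Hom}(\mathcal U_t,\mathcal V_s)=0$ for $s\le t$, and $\mathcal T=\mathcal U_t*\mathcal V_t$.*

*Proof.* First, $\tau_{\le t}P$ is a module. Indeed, if $N[d]$ is a summand of it with $N\in\mathcal H$ and $d\ne0$, then $\operatorname{Hom}(\tau_{\le t}P,N[d])=\operatorname{Hom}(P,N[d])=0$, so $N=0$.

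Let $Y=\tau_{\le s}P'$. For $d\le0$, comparison of phases gives $\operatorname{Hom}(\tau_{>t}P,Y[d])=0$. For $d\ge1$, use the exact sequence
$$\operatorname{Hom}(P,Y[d])\to\operatorname{Hom}(\tau_{>t}P,Y[d])\to\operatorname{Hom}(\tau_{\le t}P,Y[d+1]).$$
The left term vanishes because $P$ is projective, and the right term because $\mathcal H$ is hereditary. This proves the first claim.

It follows that $\mathcal U_t*\mathcal V_t$ is a triangulated subcategory. It contains the projectives, so it is $\mathcal T$. ∎

These semiorthogonal decompositions give exact projection functors and triangles
$$\Gamma_tX\to X\to L_tX\to,\qquad \mathcal U_t=\ker L_t,\qquad\mathcal V_t=\ker\Gamma_t.$$
On projectives, $\Gamma_t$ and $L_t$ agree with $\tau_{>t}$ and $\tau_{\le t}$. For $s<t$ outside $\Phi$ we have $\mathcal U_t\subset\mathcal U_s$ and $\mathcal V_s\subset\mathcal V_t$. The functor $G_{s,t}=L_t\Gamma_s\cong\Gamma_sL_t$ is a projection onto $\mathcal C_{s,t}=\mathcal U_s\cap\mathcal V_t$, and there are triangles
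$$\Gamma_tX\to\Gamma_sX\to G_{s,t}X\to,\qquad G_{s,t}X\to L_tX\to L_sX\to. \tag{4}$$
For $P$ projective, $G_{s,t}P$ is the part of the HN filtration with phases in $(s,t)$. These objects generate $\mathcal C_{s,t}$, because the projectives generate $\mathcal T$.

For each $X$ we have $\Gamma_tX=0$ for $t\gg0$ and $L_tX=0$ for $t\ll0$, since this holds for projectives. So any increasing sequence $(t_j)_{j\in\mathbb Z}$ outside $\Phi$, unbounded in both directions, gives
$$K_0(\mathcal T)=\bigoplus_jK_0(\mathcal C_{t_j,t_{j+1}}),\qquad [X]=\sum_j[G_{t_j,t_{j+1}}X]. \tag{5}$$

**Lemma 3.2.** *Let $t$ lie in the gap $(a,b)$, and let $N$ be a semistable module of phase $\phi$.*

1. *$\Gamma_tN\in\mathcal P(\ge b)$ and $L_tN\in\mathcal P(\le a+1)$.*
2. *If $\phi<b$ then $\Gamma_tN=0$. If $\phi>a+1$ then $L_tN=0$.*
3. *If $b\le\phi\le a+1$, then $\Gamma_tN\in\mathcal P([b,\phi])$ and $L_tN\in\mathcal P([\phi,a+1])$.*
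4. *$m(\Gamma_tN)+m(L_tN)\le |Z(N)|/(b-a)$.*

*Moreover, $\Gamma_t$ and $L_t$ preserve both $\mathcal P(a)$ and $\mathcal P(b)$.*

*Proof.* For part 1, apply the two functors to $N\in P^0*P^1[1]$. On projectives they take values in $\mathcal P(\ge b)$ and $\mathcal P(\le a)$ respectively.

If $\phi<b$, then the map $\Gamma_tN\to N$ vanishes by part 1. It is adjoint to the identity of $\Gamma_tN$, so $\Gamma_tN=0$. The other half of part 2 is dual.

Part 3 follows from part 1, since $\Gamma_tN\in L_tN[-1]*N$ and $L_tN\in N*\Gamma_tN[1]$.

Part 4 is clear in the situation of part 2. In the situation of part 3, the HN factors of $\Gamma_tN$ and $L_tN$ have phases in $[b,a+1]$, and their charges add up to $Z(N)$. Projecting onto the bisector of this sector gives
$$|Z(N)|\ge\sin\big(\tfrac{\pi}{2}(b-a)\big)\,\big(m(\Gamma_tN)+m(L_tN)\big).$$
Now use $\sin(\pi x/2)\ge x$ on $[0,1]$.

For the last assertion it suffices, by extensions and shifts, to show that $\Gamma_tN,L_tN\in\mathcal P(\phi)$ when $N$ is a stable module with $\phi\in\{a,b\}+\mathbb Z$. By part 2, only $\phi=b$ and $\phi=a+1$ need an argument.

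If $\phi=b$, then $\Gamma_tN\in\mathcal P(b)$. So $L_tN$ is the cone of a map in $\mathcal P(b)$, and lies in $\mathcal P(b+1)*\mathcal P(b)$. Part 1 excludes phase $b+1$. If $\phi=a+1$, then $L_tN\in\mathcal P(a+1)$, so $\Gamma_tN\in\mathcal P(a+1)*\mathcal P(a)$. Part 1 excludes phase $a$. ∎

For $\psi\in\Phi$, let $\mathcal E_\psi$ be the set of members of $\mathcal E$ of phase $\psi$. Put $\mathcal C_\psi=\mathcal C_{s,t}$, where $s$ and $t$ lie in the gaps immediately below and above $\psi$. Thus $\mathcal C_\psi$ is generated by the HN factors of phase $\psi$ of the projectives.

**Proposition 3.3.**

1. *$\mathcal C_\psi=\operatorname{tri}\mathcal E_\psi$ for all $\psi\in\Phi$.*
2. *$\mathcal E\subset\mathcal H\cup\mathcal H[-1]$.*
3. *$\mathcal E$ has exactly $n$ orbits under the grading shift. If $E_1,\dots,E_n$ represent them, the classes $[\pi E_j]$ form a basis of $K_0(\mathcal D)$.*

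*Proof.* By Lemma 3.2, $L_s$ and $\Gamma_t$ restrict to exact endofunctors of $\mathcal P(\psi)$. Their common kernel $\mathcal P(\psi)\cap\mathcal C_\psi$ is therefore a Serre subcategory. It contains the HN factors of phase $\psi$ of the projectives, so it contains $\mathcal E_\psi$. Those HN factors lie in $\langle\mathcal E_\psi\rangle$ and generate $\mathcal C_\psi$. This proves part 1.

Write $E\in\mathcal E_\psi$ as $N[d]$ with $N$ a module. Then $\Gamma_sN=N=L_tN$, so $\psi\le\phi(N)\le\psi+1$ by Lemma 3.2(2). Hence $d\in\{0,-1\}$.

Each $\mathcal E_\psi$ is simple-minded. By part 1, Lemma 2.1 and (5), $\mathcal E$ is a basis of $K_0(\mathcal T)$. Let $q$ act on $K_0(\mathcal T)$ by the grading shift. Orbit representatives of $\mathcal E$ and of $\mathcal I$ are then two bases over $\mathbb Z[q^{\pm1}]$, so both have $n$ elements. The surjection $K_0(\mathcal T)\to K_0(\mathcal D)\cong\mathbb Z^n$ turns $q$ into $-1$. So the $n$ classes $[\pi E_j]$ generate $\mathbb Z^n$ and form a basis. ∎

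Call $\eta\in(0,\tfrac12]$ a *separation constant* for $\sigma$ if
$$\phi(E')-\phi(E)\ge\eta\quad\text{for all distinct }E,E'\in\mathcal E\text{ with }\operatorname{Hom}(E,E')\ne0.$$
Such a constant exists: these differences are positive by stability, and there is a shortest gap. The next estimate depends only on $\eta$ and the masses. It stays uniform when the phases of two factors with no maps between them come together.

**Proposition 3.4.** *Let $\eta$ be a separation constant and let $\mu=\min_j|Z(E_j)|$. Give $K_0(\mathcal D)_{\mathbb R}$ the Euclidean norm with orthonormal basis $[\pi E_j]$. Then every semistable $N$ satisfies*
$$\|\pi N\|\le\frac{6n^2}{\mu\eta}\,|Z(N)|.$$

*Proof.* Passing to stable factors and shifting, we may assume that $N$ is a stable module. Put $\delta=\eta/n$, and call a gap *wide* if its length is at least $\delta$.

A half-open unit interval contains at most $n$ points of $\Phi$. So any $n$ consecutive gaps have total length at least $1$, and one of them is wide. The wide gaps therefore cut $\Phi$ into clusters of at most $n$ points, each of diameter less than $\eta$.

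Consider a cluster with least element $\alpha$ and greatest element $\beta$. Choose $s$ and $t$ in the wide gaps immediately below and above it, and put $G=G_{s,t}$. Since $\beta-\alpha<\eta$, the members of $\mathcal E$ with phases in the cluster are simple-minded. Let $\mathcal A\subset\mathcal P([\alpha,\beta])$ be the heart they generate.

The functor $G$ sends projectives into $\mathcal A$. By (1), $GN$ is the cone of a map in $\mathcal A$, so there is a triangle
$$A'[1]\to GN\to A''\to,\qquad A',A''\in\mathcal A.$$

By (4) and Lemma 3.2(1), the fibre of $\Gamma_sN\to GN\to A''$ lies in $\Gamma_tN*A'[1]\subset\mathcal P(>\beta)$. Hence $A''=\tau_{\le\beta}\Gamma_sN$. Similarly, the cone of $A'[1]\to GN\to L_tN$ lies in $A''*L_sN\subset\mathcal P(<\alpha+1)$. Hence $A'[1]=\tau_{\ge\alpha+1}L_tN$. Lemma 3.2(4) now gives
$$m(A'),\ m(A'')\le|Z(N)|/\delta.$$

The charges of the simples of $\mathcal A$ have modulus at least $\mu$ and lie in a sector of angle at most a right angle. So every $A\in\mathcal A$ satisfies
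$$m(A)\ge|Z(A)|\ge\frac{\mu}{\sqrt2}\operatorname{length}_{\mathcal A}(A)\ge\frac\mu{\sqrt2}\|\pi A\|.$$
Therefore $\|\pi GN\|\le2\sqrt2\,|Z(N)|/(\mu\delta)$.

Finally, $GN\ne0$ forces $\Gamma_sN\neq0$ and $L_tN\ne0$. Then $\alpha\le\phi(N)\le\beta+1<\alpha+2$ by Lemma 3.2(2). At most $2n$ clusters satisfy this. Summing over them using (5) proves the estimate, since $4\sqrt2<6$. ∎

Propositions 3.3 and 3.4 prove Theorem B(1) and (2). By (D), $\operatorname{Stab}$ is a complex manifold of dimension $n$, with the central charge as local coordinate.

## 4. The stratification

**Lemma 4.1.** *Let $X\ne0$. For all $\sigma'$ near $\sigma$ we have $\ell_{\sigma'}(X)\le\ell_\sigma(X)$. If equality holds, the multisets of stable factors agree.*

*Proof.* Suppose that all $\phi^\pm$ change by less than $\epsilon\le\frac16$ from $\sigma$ to $\sigma'$. For small $\epsilon$, the $\sigma'$-ordered filtrations of the $\sigma$-HN factors of $X$ concatenate to a $\sigma'$-ordered filtration of $X$. So we may assume $X\in\mathcal P_\sigma(\psi)$.

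Let $A_1,\dots,A_r$ be its $\sigma'$-stable factors. Their $\sigma$-HN factors $Y$ have phases within $2\epsilon$ of $\psi$, and the charges $Z_\sigma(Y)$ add up to $Z_\sigma(X)$. So $|Z_\sigma(Y)|\le2|Z_\sigma(X)|$. By the support property of $\sigma$, the numbers $Z_\sigma(Y)$ lie in a finite set independent of $\sigma'$ and $\epsilon$.

For small $\epsilon$, every $Y$ must therefore have phase exactly $\psi$. Then the $A_i$ are the factors of a filtration of $X$ in $\mathcal P_\sigma(\psi)$, and both claims follow from the Jordan–Hölder theorem. ∎

In particular, stability of a given object is an open condition. Define
$$\ell(\sigma)=\sum_{i=1}^n\ell_\sigma(P_i)\ \ge n.$$
Two stability conditions lie in the same *stratum* if each $P_i$ has the same multiset of stable factors for both. By Lemma 4.1, the sets $\{\ell\le r\}$ are open, and each stratum in $\{\ell=r\}$ is relatively open in $\{\ell=r\}$.

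Let $S$ be a stratum with $\ell=r$. The set $\mathcal E$ is constant on $S$; fix orbit representatives $E_1,\dots,E_n$. Put
$$W_S=\big\{\sigma\in S\cup\{\ell<r\}:\ E_1,\dots,E_n\text{ are }\sigma\text{-stable}\big\}.$$
This is an open set containing $S$ as a closed subset. By Proposition 3.3(3), the map
$$\kappa:W_S\to\mathbb R_{>0}^n\times\mathbb R^n,\qquad\sigma\mapsto\big((|Z(E_j)|)_j,\ (\phi(E_j))_j\big)$$
is a local diffeomorphism.

**Lemma 4.2.** *Let $\sigma_t$, for $0\le t<t_*<\infty$, be a continuous path in $S$. Suppose that $\kappa(\sigma_t)$ converges in $\mathbb R_{>0}^n\times\mathbb R^n$ as $t\to t_*$, and that the $\sigma_t$ have a common separation constant. Then $\sigma_t$ converges to a point of $S$.*

*Proof.* The charges $Z_t$ converge. By Proposition 3.4, the $\sigma_t$ have the support property with a common norm and a common constant $C$. Choose $t_0$ so that all later charges, including the limit, lie in the open ball of radius $1/C$ about $Z_{t_0}$. By (D) and uniqueness of path lifting, $\sigma_t$ converges to some $\sigma_*\in\operatorname{Stab}$. It remains to show that $\sigma_*\in S$.

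Let $\mathcal E$ be the set attached to $S$. Its members are $\sigma_*$-semistable by continuity. Let $\mathcal F_\psi$ be the set of those of $\sigma_*$-phase $\psi$. It is simple-minded. Indeed, its members are $\sigma_0$-stable, maps between distinct members vanish because of the common separation constant, and negative extensions vanish by $\sigma_*$-semistability.

The factors of $P_i$ can be listed in only finitely many orders. So one list occurs in a $\sigma_t$-ordered filtration for a sequence $t\to t_*$. The $\sigma_*$-phases are non-increasing along that filtration. Thus the $\sigma_*$-HN factors of phase $\psi$ of projectives lie in $\langle\mathcal F_\psi\rangle$, and each member of $\mathcal F_\psi$ is a subquotient of one of them.

By Proposition 3.3(1) for $\sigma_*$ and Lemma 2.1,
$$\langle\mathcal F_\psi\rangle\subset\langle\mathcal E_\psi(\sigma_*)\rangle$$
are both hearts of bounded t-structures on $\mathcal C_\psi(\sigma_*)$. Nested hearts of bounded t-structures are equal, so their simple objects agree. Hence all members of $\mathcal E$ are $\sigma_*$-stable. The filtrations just found are then $\sigma_*$-ordered, and $\sigma_*\in S$. ∎

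Let $S_0=\{\ell=n\}$, the open set on which all indecomposable projectives are stable. If it is nonempty, it is a stratum with $\mathcal E=\mathcal I$, and we take $E_j=P_j$.

**Proposition 4.3.** *If $S_0\ne\emptyset$, then $\kappa$ is a diffeomorphism from $S_0$ onto $\mathbb R_{>0}^n\times\Omega$.*

*Proof.* The image lies in $\mathbb R_{>0}^n\times\Omega$ by stability. This set is convex, and the differences $w(P')-w(P)$ in the definition of $\Omega$ have a positive lower bound on any compact segment. So Lemma 4.2 and the local diffeomorphism property allow us to lift every segment starting in the image. Thus $\kappa$ is onto.

For injectivity, let $\sigma,\sigma'\in S_0$ have the same image, with phase function $w\in\Omega$ and separation constant $\eta$. They have the same central charge. By (U), it suffices to show that every $\sigma$-stable module $N$ of phase $\phi$ satisfies
$$N\in\mathcal P_{\sigma'}([\phi-1+\eta,\ \phi+1-\eta]). \tag{6}$$

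This is clear if $N$ is projective. Otherwise, take the resolution (1) to be minimal and decompose its terms into indecomposables. No component of the differential is invertible. So for each summand $P$ of $P^0$ the map $P\to N$ is nonzero, which gives $w(P)\le\phi$. Likewise, for each summand $P'$ of $P^1$ the map $N\to P'[1]$ is nonzero, which gives $w(P')\ge\phi-1$.

Each $P'$ has a nonzero component to some $P$, since the differential is injective. Each $P$ receives a nonzero component from some $P'$, since $N$ has no projective summand. Along such a component, $w$ increases by at least $\eta$. Hence
$$w(P)\in[\phi-1+\eta,\ \phi],\qquad w(P')+1\in[\phi,\ \phi+1-\eta].$$
Since $N\in P^0*P^1[1]$, this proves (6). ∎

## 5. Pushing off the other strata

We first describe the case in which all stable factors of projectives are modules.

**Lemma 5.1.** *Suppose $\mathcal E=\mathcal E(\sigma)\subset\mathcal H$. Then each $P\in\mathcal I$ has a unique quotient $E_P$ in $\mathcal E$, and $P\mapsto E_P$ is a bijection $\mathcal I\to\mathcal E$ commuting with the grading shift. Moreover:*

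1. *If $\operatorname{Hom}(E_P,E_{P'})\ne0$, then $\operatorname{Hom}(P,P')\ne0$.*
2. *If $\phi(E_P)=\phi(E_{P'})$ and $\operatorname{Ext}^1(E_P,E_{P'})\neq0$, then $\operatorname{Hom}(P',P)\ne0$.*
3. *If the function $P\mapsto\phi(E_P)$ belongs to $\Omega$, then $\sigma\in S_0$.*

*Proof.* An ordered filtration of $P$ is now a filtration by submodules. Let $E_P$ be its last factor, with choices made compatibly with the grading shift. Then $E_P$ is a quotient of $P$, of phase $\phi^-(P)$.

Distinct members of $\mathcal I$ have no common nonzero quotient, so $P\mapsto E_P$ is injective. Both sets consist of $n$ free orbits, so it is bijective. For the same reason as injectivity, no $E_{P'}$ with $P'\ne P$ is a quotient of $P$.

For part 1, lift the nonzero composite $P\to E_P\to E_{P'}$ to $P'$.

For part 2, let $\psi$ be the common phase and take a non-split extension
$$0\to E_{P'}\to M\to E_P\to0.$$
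Lift $P\to E_P$ to a map $P\to M$. It factors through the last HN factor $Y=\tau_{\le\psi}P\in\mathcal P(\psi)$, which is a quotient module of $P$.

The map $Y\to M$ is an epimorphism in $\mathcal P(\psi)$: its image maps onto $E_P$, the object $E_{P'}$ is simple, and the extension does not split. Its kernel is a subobject of $Y$, so lies in $\langle\mathcal E_\psi\rangle\subset\mathcal H$. Hence $Y\to M$, and with it $P\to M$, is a surjection of modules. The nonzero map $P'\to E_{P'}\to M$ therefore lifts to a nonzero map $P'\to P$.

For part 3, let $E_{P'}$ be the first factor of an ordered filtration of $P$. The composite $P'\to E_{P'}\to P$ is nonzero, and $\phi(E_{P'})\ge\phi(E_P)$. The definition of $\Omega$ forces $P'=P$. The composite is then invertible, so $P\cong E_P$ is stable. ∎

**Proposition 5.2.** *Let $S\ne S_0$ be a stratum. There is a smooth vector field $v$ on $W_S$ whose trajectory $\sigma_t$ through any $\sigma_0\in S$ has these properties:*

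1. *$\sigma_t\in S$ for all $t\le0$ sufficiently close to $0$.*
2. *For some $t>0$, the point $\sigma_t$ is defined and lies in $W_S\setminus S$.*

*Proof.* We define $v$ in the coordinates $\kappa$. It keeps the masses fixed and moves the phases $\phi_j=\phi(E_j)$. Write $\phi_t(E)$ for the $\sigma_t$-phase of $E\in\mathcal E$.

*Case I: $\mathcal E\not\subset\mathcal H$.* Put $\omega(E)=0$ for $E\in\mathcal H$ and $\omega(E)=-1$ for $E\in\mathcal H[-1]$. This covers $\mathcal E$ by Proposition 3.3(2). Let $v=\sum_j\omega(E_j)\,\partial/\partial\phi_j$. Then for all $E\in\mathcal E$,
$$\phi_t(E)=\phi_0(E)+t\,\omega(E).$$

*Case II: $\mathcal E\subset\mathcal H$.* Fix $w\in\Omega$ and put $\omega(E_P)=w(P)$. The bijection in Lemma 5.1 depends only on $\mathcal E$, hence only on $S$. Let $v=\sum_j(\omega(E_j)-\phi_j)\,\partial/\partial\phi_j$. Then for all $E\in\mathcal E$,
$$\phi_t(E)=e^{-t}\phi_0(E)+(1-e^{-t})\,\omega(E).$$

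In both cases, for $E,E'\in\mathcal E$:

- (a) if $\operatorname{Hom}(E,E')\ne0$, then $\omega(E)\le\omega(E')$;
- (b) if $\phi_0(E)=\phi_0(E')$ and $\operatorname{Hom}(E,E'[1])\ne0$, then $\omega(E)\ge\omega(E')$.

In Case I these follow from $\operatorname{Hom}(\mathcal H,\mathcal H[-1])=0$ and $\operatorname{Hom}(\mathcal H[-1],\mathcal H[1])=0$. In Case II they follow from Lemma 5.1(1) and (2).

*Proof of property 1.* Take a $\sigma_0$-ordered filtration of $P_i$. Suppose a factor $E'$ is immediately followed by a factor $E$ of the same phase, with $\omega(E')>\omega(E)$. By (b), the connecting map $E\to E'[1]$ vanishes, so we can interchange them. We may therefore assume that $\omega$ is non-decreasing along each run of equal phases.

For $t<0$, the coefficient of $\omega$ in $\phi_t$ is negative. So $\phi_t$ is non-increasing along each run. For $t$ close to $0$, the strict inequalities between different runs persist. The factors stay stable in $W_S$, so the same filtration is $\sigma_t$-ordered. Thus $\sigma_t\in S$.

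*Proof of property 2.* Suppose that the maximal forward trajectory, defined on $[0,t_*)$, stays in $S$.

Assume first that $t_*<\infty$. If $\eta$ is a separation constant for $\sigma_0$, then by (a), $e^{-t_*}\eta$ is one for every $\sigma_t$. By Lemma 4.2 the trajectory converges to a point of $S\subset W_S$. This contradicts maximality.

So $t_*=\infty$. In Case I, some $P_i$ has a stable factor in $\mathcal H[-1]$. For large $t$, the last factor of a $\sigma_t$-ordered filtration of $P_i$ must lie in $\mathcal H[-1]$. This contradicts $\operatorname{Hom}(P_i,\mathcal H[-1])=0$.

In Case II, the function $P\mapsto\phi_t(E_P)$ tends to $w$, so it lies in the open set $\Omega$ for large $t$. Lemma 5.1(3) gives $S=S_0$, again a contradiction. ∎

**Proposition 5.3.** *For every compact $K\subset\operatorname{Stab}$ there is a diffeomorphism $h$ of $\operatorname{Stab}$ with $h(K)\subset S_0$.*

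*Proof.* By Lemma 4.1, $\ell$ has a finite maximum $r$ on $K$. The set $K\cap\{\ell=r\}$ is compact, so it meets only finitely many strata. We use induction on $r$, and for fixed $r$ on the number of these strata. If $r=n$ there is nothing to prove. Otherwise, let $S$ be one of them and let $v$ be the vector field of Proposition 5.2.

A trajectory of $v$ starting outside $S$ never enters $S$ in forward time. Indeed, $S$ is closed in $W_S$, so there would be a first time of entry, contradicting Proposition 5.2(1).

By Proposition 5.2(2) and continuity of the flow, we can cover $K\cap S$ by finitely many compact sets $K_i\subset W_S$ and choose times $t_i>0$ with the following property: the flow is defined on $K_i\times[0,t_i]$ and carries $K_i$ into $W_S\setminus S$ at time $t_i$.

Choose a smooth compactly supported function $\rho:W_S\to[0,1]$ equal to $1$ on the images of all the sets $K_i\times[0,t_i]$. Extend $\rho v$ by zero to $\operatorname{Stab}$. It has a complete flow $h_t$, which is the identity outside $W_S$. Its nonconstant trajectories are orientation-preserving reparametrisations of pieces of trajectories of $v$. So they too cannot enter $S$ from outside.

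For $t\ge\max t_i$ we therefore have
$$h_t(K\cap W_S)\subset W_S\setminus S\subset\{\ell<r\}.$$
Thus $h_t(K)$ lies in $\{\ell\le r\}$ and meets fewer strata with $\ell=r$ than $K$ does. The induction hypothesis applies to it. ∎

**Proof of Theorem B(3).** By Lemma 2.2, $\operatorname{Stab}$ is nonempty. Proposition 5.3, applied to a point, shows that $S_0$ is nonempty. By Proposition 4.3, $S_0$ is diffeomorphic to an open convex subset of $\mathbb R^{2n}$, hence to $\mathbb R^{2n}$.

By Proposition 5.3, every compact subset of $\operatorname{Stab}$ lies in an open set $h^{-1}(S_0)\cong\mathbb R^{2n}$. This already shows that $\operatorname{Stab}$ is connected with trivial homotopy groups, hence contractible. Since it is metrisable, (BS) shows that it is diffeomorphic to $\mathbb R^{2n}$. ∎

## 6. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Suppose all oriented cycles have positive degree. Any path can be reduced to a path of length less than $n$ by deleting cycles of length at most $n$, each of degree at least $1$. So the degree of a path tends to $+\infty$ with its length. Hence $kQ$ is bounded below and has finite-dimensional graded pieces. It is graded hereditary, and its indecomposable projectives up to shift are the $n$ modules $e_ikQ$. Theorem B applies.

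Now let $c$ be an oriented cycle of degree $d\le0$ at a vertex $i$. Put $P=e_ikQ\in\operatorname{per}kQ$, and suppose that a locally finite stability condition exists.

If $d<0$, the powers of $c$ give nonzero maps $P\to P[jd]$ for all $j\ge1$. This is impossible once $\phi^+(P)+jd<\phi^-(P)$.

If $d=0$, let $p\in k[x]$ be monic and irreducible. Comparing longest paths shows that $p(c)\in\operatorname{End}(P)=(e_ikQe_i)^0$ is not invertible. So it is not invertible on some HN factor $Y$ of $P$. Since $Y$ has finite length in its slice, $p(c)$ has nonzero kernel on $Y$.

For fixed $Y$, the kernels belonging to distinct $p$ form a direct sum, because the polynomials are pairwise coprime. So only finitely many $p$ occur for each of the finitely many HN factors. But $k[x]$ has infinitely many monic irreducible polynomials, a contradiction. ∎

**Proof of Corollary C.** In each case, the rank of the Grothendieck group is the number of simple modules.

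(a) Apply Theorem B to the hereditary algebra placed in degree $0$. Its perfect and bounded derived categories agree.

(b) Let $\Lambda=k\Delta/J^2$. Let $Y_i$ be projective resolutions of the simple modules, and let $A$ be the dg endomorphism algebra of $\bigoplus Y_i$. The simples generate $D^b(\operatorname{mod}\Lambda)$, so $D^b(\operatorname{mod}\Lambda)\simeq\operatorname{per}A$ by derived Morita theory [Ke].

The algebra $\Lambda$ is Koszul and its quadratic dual has no relations. Thus $H^*A=\operatorname{Ext}^*_\Lambda(\Lambda/J,\Lambda/J)$ is a path algebra $kQ$ with every arrow in degree $1$. Choosing a cocycle $Y_i\to Y_j[1]$ for each arrow defines a quasi-isomorphism $kQ\to A$. So $D^b(\operatorname{mod}\Lambda)\simeq\operatorname{per}kQ$, and Theorem A applies.

(c) By [V], each block of a derived-discrete algebra is derived equivalent to a Dynkin path algebra or is Morita equivalent to a gentle one-cycle algebra. By [KaY, Theorem 1.1], the bounded derived category of a gentle one-cycle algebra of finite global dimension is equivalent to $\operatorname{per}kQ$ for an acyclic graded quiver $Q$ of type $\widetilde A$. Apply Theorem A to the disjoint union of the resulting quivers. ∎
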